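# The quantum chromatic number cannot be approximated: five colours versus any number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge5$, it is undecidable whether a graph is quantum $5$-colourable or is not even approximately quantum $k$-colourable. Hence no computable graph parameter approximates the quantum chromatic number, however weak a guarantee is asked for. There are also graphs with commuting-operator chromatic number at most $5$ and arbitrarily large approximate quantum chromatic number. The proof rests on a new finite-dimensional construction of quantum colourings, which gives quantum $5$-colourings of Kneser graphs of unbounded chromatic number. Without a trace the situation is the opposite: the $C^*$-chromatic number is determined, up to a factor of two, by the Lovász theta number.

## 1. Introduction

Graphs are finite and simple. A *$k$-colouring of $G$ in a nonzero unital $C^*$-algebra* is a family of projections $P_{x,c}$ ($x\in V(G)$, $c\in[k]$) such that
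$$\sum_cP_{x,c}=1,\qquad P_{x,c}P_{y,c}=0\quad(x\sim y).$$
The least possible $k$ depends on the algebras allowed. Taking $\mathbb C$, matrix algebras, the ultrapower $\mathcal R^\omega$ of the hyperfinite II$_1$ factor, algebras with a tracial state, and all algebras gives, respectively,
$$\chi\ \ge\ \chi_q\ \ge\ \chi_{qa}\ \ge\ \chi_{qc}\ \ge\ \chi_{C^*}.$$
The first four describe perfect strategies for the colouring game in the standard models [CMNSW, PSSTW, KPS]. Brannan, Ganesan and Harris [BGH] extended this hierarchy to quantum graphs.

The *projective rank* $\xi_f(G)$ is the infimum of $d/\rho$ over assignments of rank-$\rho$ projections in $M_d$ to the vertices, with adjacent projections orthogonal [MR].

Two basic questions are whether these parameters can be computed, even roughly, and how far apart they can be.

### Previous results

*Computability.* Quantum $3$-colourability is undecidable [Ji, Sl, Ha], even with a gap in the winning probability [CuM]. Undecidability of quantum $k$-colourability for each $k\ge4$ was proved in 2026 by Kidmose-Frederiksen and Nielsen [KN], by Mančinska (see [KN]), and in gapped form by Culf [Cu]. Gapped independent set games are also undecidable [MSSV]. The colouring results distinguish $k$ colours from $k+1$. To my knowledge, no earlier result excludes a computable $A$ with, for example, $\chi_q\le A\le2^{\chi_q}$.

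*Separations.* Ciardo and Mottet [CM], completing the programme of [Ci], constructed graphs with $\chi_q=3$ and arbitrarily large $\chi$. They use the $4$-to-$1$ games reduction of Fei, Minzer and Wang [FMW], and their lower bound concerns classical colourings only. Between quantum models, [Ha] and $\mathrm{MIP}^*=\mathrm{RE}$ [JNVWY] give a graph with $\chi_{qc}=3<\chi_{qa}$. I know of no earlier unbounded separation at a fixed number of colours.

### New results

**Theorem 1.** Given a Turing machine $\mathcal M$ and an integer $k\ge5$, one can compute a graph $G$ such that:

* if $\mathcal M$ halts, then $\chi_q(G)\le5$ and $\xi_f(G)\le2+1/k$;
* if $\mathcal M$ does not halt, then $\chi_{qa}(G)>k$ and $\xi_f(G)\ge k$.

**Corollary 2.**

1. Let $\beta$ be $\chi_q$, $\chi_{qa}$ or $\xi_f$. There is no computable integer-valued graph parameter $A$ and nondecreasing function $\psi$ with $\beta\le A\le\psi(\beta)$.
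2. For every $k$ there is a graph with $\chi_{qc}\le5$ and $\chi_{qa}>k$.
3. For every graph $H$ containing $K_5$, it is undecidable whether a given graph has a quantum homomorphism to $H$.

Part 2 is an unbounded form of the failure of Tsirelson's problem. Part 3 proves, for almost all graphs $H$, the quantum Hell–Nešetřil conjecture stated in [KN].

The halting case of Theorem 1 uses the following theorem.

**Theorem 3.** There is an absolute constant $\varepsilon_0>0$ with the following property. Let $Y$ be a graph, $\Omega$ a nonempty finite set, and $\phi:V(Y)\times\Omega\to\mathbb R$ a function such that

1. $|\phi(x,\alpha)+\phi(y,\alpha)|\le1$ for all $x\sim y$ and all $\alpha$;
2. for each $x$, at most $\varepsilon_0|\Omega|$ indices $\alpha$ satisfy $|\phi(x,\alpha)|\le3$.

Then $\chi_q(Y)\le5$.

**Corollary 4.** There is $c>0$ such that, for $1\le r\le c\sqrt n$, the Kneser graph $KG(2n+r,n)$ has $\chi_q\le5$.

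Its classical chromatic number is $r+2$ [Lo]. Thus Lovász's topological lower bound fails for quantum colourings by an unbounded amount.

Finally, write $\bar\vartheta(G)$ for the Lovász theta number of the complement of $G$.

**Theorem 5.** Every graph satisfies $\lceil\bar\vartheta(G)\rceil\le\chi_{C^*}(G)\le2\lceil\bar\vartheta(G)\rceil$.

The lower bound is due to Ortiz and Paulsen [OP], and the upper bound is new.

I do not know whether $5$ can be replaced by $3$ or $4$ in Theorem 1. The reduction is computable, and no bound on its running time is claimed.

**Credit.** With scalars in place of operators, Sections 3 and 4 amount to a proof of the factor-two hardness of Vertex Cover, a 2026 theorem of OpenAI [O1]. To my understanding, two of the ideas used there occur in [O1, O2]: playing one game for each pair of positions, and turning an independent set into a Lipschitz function. I claim no priority for them. The new parts are the operator-valued analysis and Theorems 3 and 5.

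## 2. The five-colour theorem

Measuring $\alpha$ and reporting the sign of $\phi(x,\alpha)$ properly $2$-colours all but a small subspace, which depends on $x$. We colour that subspace with three further colours, using vectors borrowed from the $2$-coloured part.

We need two standard facts.

**(F1) Expanders** (see [HLW]). There is an integer $\Delta$ such that, for all large $N$, there are permutations $\pi_1,\dots,\pi_\Delta$ of $[N]$ with
$$\sum_j|\pi_jX\,\triangle\,X|\ge\min(|X|,N-|X|)\qquad(X\subseteq[N]).$$

**(F2) Restricted isometries.** For each integer $b\ge2$ there is $\varepsilon(b)>0$ such that, for all large $d$, some $J:\mathbb C^{bd}\to\mathbb C^d$ satisfies $JJ^*=b\cdot1$ and
$$\tfrac23\|v\|^2\le\|Jv\|^2\le\tfrac43\|v\|^2$$
for every $v$ with at most $\varepsilon(b)\,bd$ nonzero coordinates.

A rescaled random real orthogonal projection has this property, by [BDDW, Theorem 5.2] and the concentration bound in [DG]. Complex vectors are handled by taking real and imaginary parts.

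### 2.1 Notation

We fix $\varepsilon_0\le\min(1/2,\varepsilon(4))$ in §2.3. Replace $\Omega$ by many copies of $\Omega\times\{\pm1\}$, with function $\pm\phi$. We may then assume that $N=|\Omega|=4d$, that $d$ is as large as we wish, and that for each $x$ at least $d$ indices satisfy $\phi(x,\alpha)>3$.

On $H=\mathbb C^\Omega$ define:

* $K_x^t$, for $t=1,2,3$, the projection onto the coordinates with $|\phi(x,\alpha)|\le t$;
* $R_x=\operatorname{diag}(\operatorname{sign}\phi(x,\alpha))\,(1-K_x^1)$;
* an isometry $S_x:\mathbb C^d\to H$ with range in the coordinates where $\phi(x,\alpha)>3$.

For $x\sim y$, hypothesis 1 gives
$$K_y^1\le K_x^2,\quad K_y^2\le K_x^3,\quad R_xR_y=-(1-K_x^1)(1-K_y^1),\quad S_x^*S_y=0.\tag{1}$$

Put $I=\mathbb C^d\otimes H$ and $\widetilde H=H\otimes H$. Unless a tensor sign is displayed, operators act on the first factor. The operators $K_x^t$ and $R_x$ act diagonally on direct sums.

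A *kernel* $\Gamma$ assigns an operator $\Gamma_{xy}$ on $I$ to each ordered edge $(x,y)$. It is *Hermitian* if $\Gamma=\Gamma^\dagger$, where $\Gamma^\dagger_{xy}=\Gamma_{yx}^*$. A *product kernel* has the form $\Gamma_{xy}=f_xg_y$, and its *weight* is $\max_x\|f_x\|\cdot\max_y\|g_y\|$. For a family $U=(U_x)$ of unitaries on $I$, put
$$\Gamma^U_{xy}=U_x^*\Gamma_{xy}U_y.$$
This operation commutes with $\dagger$, and both preserve product kernels and their weights.

### 2.2 Two lemmas

Call $\Gamma-\Gamma^U$ a *boundary* if $\Gamma$ is a product kernel of weight at most $1$. Put $p=\Delta+4$.

**Lemma 6.** If $f_x,g_x$ are contractions on $\mathbb C^d$, then the kernel $f_xg_y\otimes1_H$ is a sum of $p$ boundaries.

*Proof.* If $F_x$ are contractions on $I$ and $U_x$ are unitaries, then $F_xU_y-U_xF_x$ is a boundary. Indeed, it equals $\Gamma-\Gamma^{U^*}$ for $\Gamma_{xy}=F_xU_y$. Every contraction on $I$ is the average of two unitaries. Hence, for contractions $F_x,G_x$,
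$$F_xG_y-G_xF_x\ \text{ is a sum of two boundaries.}\tag{2}$$
It therefore suffices to write $h_x\otimes1$ as a sum of $\Delta+2$ boundaries, where $h_x=g_xf_x$.

Let $D_x=c_x(1-K_x^2)$, with $c_x\in[1,2]$ chosen so that $\operatorname{Tr}D_x=N$. The diagonal entries of $1-D_x$ lie in $[-1,1]$ and sum to zero. Their sum over any set $X$ thus has modulus at most $\min(|X|,N-|X|)$.

By (F1) and the max-flow min-cut theorem, these entries are the divergence of a flow on the edges $(\alpha,\pi_j\alpha)$ with values in $[-1,1]$. In matrix form,
$$1-D_x=\sum_{j=1}^\Delta\bigl(D_{j,x}-W_jD_{j,x}W_j^*\bigr),$$
where the $D_{j,x}$ are diagonal contractions and $W_j$ is the permutation matrix of $\pi_j$. Since $W_j$ does not depend on $x$, the kernel $h_x\otimes(1-D_x)$ is a sum of $\Delta$ boundaries.

Finally, take $F_x=-\frac12h_x\otimes D_xR_x$ and $G_x=1\otimes R_x$. By (1),
$$F_xG_y=\tfrac12h_x\otimes D_x,\qquad G_xF_x=-\tfrac12h_x\otimes D_x.$$
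So $h_x\otimes D_x$ is a sum of two boundaries, by (2). ∎

Put $s=4p+1$ and $\mathcal K=\widetilde H^{\oplus(2s+1)}$. Call a kernel *admissible* if it is Hermitian and is a sum of at most $s$ product kernels of total weight at most $1/\sqrt2$.

**Lemma 7.** If $\Gamma$ is admissible, there are isometries $a_x:I\to\mathcal K$ with $K_x^2a_x=0$ and $a_x^*a_y=\Gamma_{xy}$ for $x\sim y$.

*Proof.* Take $J$ from (F2) with $b=4$. Then $E=J^*/2$ is an isometry $\mathbb C^d\to H$ with $\|K_x^3E\|^2\le1/3$. Put
$$E_x=(1-K_x^3)E\,\bigl(E^*(1-K_x^3)E\bigr)^{-1},\qquad E'_x=(1-K_x^2)E.$$
We have $\|E_x\|^2\le2$ and $\|E_x'\|\le1$. By (1), $E_x^*E'_y=1$ for $x\sim y$.

Write $\Gamma_{xy}=\sum_{i=1}^sf_{i,x}g_{i,y}$, with weights $w_i$. Rescale the factors so that $\|f_{i,x}\|^2\le w_i/\sqrt2$ and $\|g_{i,x}\|^2\le\sqrt2\,w_i$. Then
$$A_{i,x}=E_xf_{i,x}^*,\qquad C_{i,x}=E'_xg_{i,x}$$
both have squared norm at most $\sqrt2\,w_i$, and both are annihilated by $K_x^2$.

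Let $a_x^0:I\to\widetilde H^{\oplus2s}$ be the column with entries $\frac12(A_{i,x}+C_{i,x})$ and $\frac12R_x(A_{i,x}-C_{i,x})$. Then
$$a_x^{0*}a_x^0=\tfrac12\sum_i\bigl(A_{i,x}^*A_{i,x}+C_{i,x}^*C_{i,x}\bigr)\le1.$$
For $x\sim y$, the minus sign in (1) gives
$$a_x^{0*}a_y^0=\tfrac12\sum_i\bigl(A_{i,x}^*C_{i,y}+C_{i,x}^*A_{i,y}\bigr)=\tfrac12(\Gamma+\Gamma^\dagger)_{xy}=\Gamma_{xy}.$$
Append the entry $S_x(1-a_x^{0*}a_x^0)^{1/2}$. The resulting column is an isometry. Its products on edges are unchanged, because $S_x^*S_y=0$. ∎

### 2.3 Proof of Theorem 3

Let $n$ be the least power of two with $n\ge4p+2$. Define the absolute constants
$$\nu=3pn-2,\qquad \ell=1+2\nu(2s+1),\qquad \varepsilon_0=\min\Bigl(\frac1{4\ell},\ \varepsilon(4),\ \varepsilon(4\ell)\Bigr).$$
The colouring will act on
$$\mathcal H=\widetilde H\oplus(\mathcal K\oplus\mathcal K)^{\oplus\nu}=H^{\oplus\ell}\otimes H.$$
Call each of the $\nu$ summands $\mathcal K\oplus\mathcal K$ a *wire*.

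A *frame* is a family of isometries $T_x:I\to\mathcal H$. Its kernel is $T_x^*T_y$, which is Hermitian. Two frames $T,T'$ are *disjoint* if $T_x^*T'_y=0$ whenever $x=y$ or $x\sim y$.

**Step 1: the initial frame.** On $H^{\oplus\ell}$, the projection $K_x^1$ has rank at most $\varepsilon_0\ell N\le d$. Choose $L_x\subseteq\operatorname{ran}S_x$ in the first copy of $H$ so that $\operatorname{ran}K_x^1\oplus L_x$ has dimension $d$. Let $t_x$ be an isometry from $\mathbb C^d$ onto this space. The *initial frame* is $t_x\otimes1$. Denote its kernel by $\Gamma_0$.

Take $J:H^{\oplus\ell}\to\mathbb C^d$ from (F2) with $b=4\ell$. There is $J_x$ of norm at most $\sqrt{3/2}$ with $J_xJK_x^2=K_x^2$. For $x\sim y$, the space $L_x$ is orthogonal to both $L_y$ and $\operatorname{ran}K_y^1$. Hence
$$t_x^*t_y=t_x^*K_x^1K_y^1t_y=(t_x^*K_x^1J_x)(JK_y^1t_y).$$
So $\Gamma_0$ is a product kernel of weight at most $\sqrt{3/2}\,\sqrt{4/3}=\sqrt2$. This bound does not depend on $\ell$, which is why the number of wires could be fixed in advance.

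Apply Lemma 6 to $\Gamma_0/\sqrt2$ and take Hermitian parts. This gives
$$\Gamma_0=\sum_{i=1}^p\bigl(\Gamma_i-\Gamma_i^{U_i}\bigr),\tag{3}$$
where each $\Gamma_i$ is Hermitian and is a sum of two product kernels of total weight at most $\sqrt2$.

**Step 2: grouping frames into triples.** We keep a list of frames, which at first contains only the initial frame. We use two operations.

* *Open a wire with $(\Gamma,U)$*, where $\Gamma$ is admissible. Take $a_x$ from Lemma 7. In an unused wire, form the frames $\xi\mapsto(a_x\xi,0)$ and $\xi\mapsto(0,R_xa_xU_x\xi)$, and add them to the list. By (1), their kernels are $\Gamma$ and $-\Gamma^U$.
* *Close a triple.* Remove three frames whose kernels sum to zero.

These yield two derived operations.

* *Split* a frame with kernel $\Gamma$, where $\Gamma/2$ is admissible. Open two wires with $(-\Gamma/2,1)$ and close a triple. Two frames with kernel $\Gamma/2$ remain.
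* *Merge* frames with kernels $\Gamma,\Gamma'$, where $\Gamma+\Gamma'$ is admissible. Open a wire with $(-\Gamma-\Gamma',1)$ and close a triple. One frame with kernel $\Gamma+\Gamma'$ remains.

Since $\Gamma_0/2$ is admissible, $n-1$ splits produce $n$ frames with kernel $\Gamma_0/n$. For each of these, open $p$ wires with $(-\Gamma_i/n,U_i)$. By (3), we obtain a group of $2p+1$ frames whose kernels sum to zero.

Every partial sum of these kernels is admissible. It involves at most $4p+1$ product kernels, of total weight at most $(2p+1)\sqrt2/n\le1/\sqrt2$. So we may merge $2p-2$ times and close the three remaining frames.

The list is now empty, and we have used exactly $2(n-1)+n(3p-2)=\nu$ wires. Thus all the frames, including the initial one, are partitioned into triples whose kernels sum to zero.

The frames are pairwise disjoint. Distinct wire frames lie in distinct copies of $\mathcal K$. A wire frame at $x$ is annihilated by $K_x^2$. The part of the initial frame at $y$ that lies in the wires is contained in $\operatorname{ran}K_y^1$, and hence in $\operatorname{ran}K_x^2$ when $y=x$ or $y\sim x$.

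**Step 3: colours 3, 4, 5.** Let $\zeta=e^{2\pi i/3}$. For each triple $(T,T',T'')$ and each $c\in\{3,4,5\}$, assign colour $c$ at $x$ to the range of
$$T_x+\zeta^cT'_x+\zeta^{2c}T''_x.$$
At a fixed $x$, these subspaces form an orthogonal decomposition of the sum of the ranges of all frames.

For $x\sim y$, subspaces of the same colour are orthogonal. For different triples this follows from disjointness. For the same triple, the relevant product is the sum of its three kernels, which is zero.

**Step 4: colours 1, 2.** In the first summand $\widetilde H$, assign colour 1 to $(\ker(R_x-1)\ominus L_x)\otimes H$ and colour 2 to $\ker(R_x+1)\otimes H$.

In a wire with isometries $a_x$, put
$$Z_x=\mathcal K\ominus(\operatorname{ran}K_x^1\oplus\operatorname{ran}a_x).$$
Assign colours 1 and 2 to the two subspaces $\{(\xi,\pm R_x\xi):\xi\in Z_x\}$.

The operator $R_x$ is unitary on $\ker K_x^1$. Hence at each $x$ the subspaces of this step are mutually orthogonal, and they fill the orthogonal complement of the frames.

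For $x\sim y$, subspaces of the same colour are orthogonal by (1). In a wire, this is the identity $\langle\xi,\eta\rangle+\langle R_x\xi,R_y\eta\rangle=0$ for $\xi\in Z_x$ and $\eta\in Z_y$.

The projections onto the five colour classes form a $5$-colouring of $Y$ on the finite-dimensional space $\mathcal H$. ∎

*Proof of Corollary 4.* Represent an $n$-subset $x$ of $[2n+r]$ by its sign vector $\sigma_x$. For $\alpha\in\{\pm1\}^{2n+r}$ put $\phi(x,\alpha)=\langle\sigma_x,\alpha\rangle/(2r)$. If $x$ and $y$ are disjoint, then $\|\sigma_x+\sigma_y\|_1=2r$, which gives hypothesis 1. A sum of $2n+r$ random signs has modulus at most $6r$ with probability $O(r/\sqrt n)$, which gives hypothesis 2. ∎

## 3. The reduction

### 3.1 The source of hardness

A game consists of a distribution $\mu$ on finitely many question pairs $(u,v)$, finite answer sets, and a winning predicate. Let $\operatorname{val}^*$ be the supremum of the winning probabilities of finite-dimensional entangled strategies.

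Call the game *satisfiable* if there are projective measurements $(A^u_a)_a$ and $(B^v_b)_b$ on one finite-dimensional space such that, for each $(u,v)\in\operatorname{supp}\mu$, the two measurements commute and $A^u_aB^v_b=0$ for all losing $(a,b)$.

**Fact 8.** Given $\mathcal M$ and a rational $\eta>0$, one can compute a game that is satisfiable if $\mathcal M$ halts and has $\operatorname{val}^*\le\eta$ otherwise.

For $\eta=1/2$ this is proved in [JNVWY, §12]. The perfect strategy there is projective, consistent and commuting, and restricting it to the support of its state gives the form above.

Satisfiability passes to parallel repetitions by tensor products. Yuen [Yu] proved that if $\operatorname{val}^*\le1/2$ and answers have $b$ bits, then the $n$-fold repetition has value $O(b\,n^{-1/4}\log n)$, with an absolute implied constant. This gives Fact 8 for every $\eta$.

### 3.2 The graph

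Let $L_0$ be a sufficiently large absolute integer constant, and put
$$L=L_0k,\qquad\delta=1/k,\qquad\gamma=\delta/L^2,\qquad\eta=\gamma^4/16.$$
Choose an integer $r\ge1$ such that $m=L^2r^2\ge600\gamma^{-5}$. Take the game from Fact 8.

Consider $m$ players, each pair of whom play a separate copy of the game. A *context* $e$ consists of a pair $(u_{jl},v_{jl})\in\operatorname{supp}\mu$ for each $j<l$. Player $j$ sees $u_{jl}$, and player $l$ sees $v_{jl}$. A player's *view* is the list of the $m-1$ questions that the player sees. In a random context, the pairs are drawn independently from $\mu$.

Let $\Sigma_j$ be the set of possible lists of $m-1$ answers of player $j$. Let $\Lambda_e\subseteq\prod_j\Sigma_j$ consist of the tuples that win all the games in context $e$.

Write $\mathbb T=\mathbb R/\mathbb Z$ and $\mathbb T_0=\frac1{2m}\mathbb Z/\mathbb Z$. A *table* for player $j$ is an element $\theta_j=(\theta_{j,a})_{a\in\Sigma_j}$ of $\mathbb T^{\Sigma_j}$. A *point* is a pair $\xi=(e,\theta)$, where $\theta=(\theta_1,\dots,\theta_m)$. A *vertex* is a point all of whose table entries lie in $\mathbb T_0$.

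For $\lambda\in\prod_j\Sigma_j$, put $\theta(\lambda)=(\theta_{j,\lambda_j})_j\in\mathbb T^m$. On $\mathbb T^m$, let $\|\cdot\|_1$ be the sum of the coordinate distances to $0$. We allow two kinds of step:

* **(i)** from a point $(e,\theta)$ to a point $(e,\theta')$, at cost $\max_{\lambda\in\Lambda_e}\|\theta(\lambda)-\theta'(\lambda)\|_1$;
* **(ii)** between two vertices in which all players, except possibly one, have the same views and tables, at cost $1/2$.

Let $\operatorname{dist}$ be the resulting path pseudometric, which may be infinite. Let $\bar\xi$ be obtained from $\xi$ by adding $1/2$ to every table entry. This is an isometric involution that preserves vertices. Define $G$ on the vertices by
$$x\sim y\iff\operatorname{dist}(x,\bar y)\le2r.$$
Distances between vertices are attained by paths through vertices, so $G$ is computable.

If some $\Lambda_e$ is empty, or if this rule creates a loop, output $K_{k+1}$ instead. The next proof shows that neither happens when the game is satisfiable.

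### 3.3 Completeness

**Proposition 9.** If the game is satisfiable, then $\chi_q(G)\le5$ and $\xi_f(G)\le2+1/k$.

*Proof.* Use one tensor copy of the satisfying measurements for each pair of players. In context $e$ this defines a projective measurement $(M_e(\lambda))_\lambda$ supported on $\Lambda_e$. In particular, $\Lambda_e\ne\emptyset$. For a vertex $x=(e,\theta)$ and $h\in\mathbb T_0^m$, put
$$Q_x(h)=\sum_{\lambda:\ \theta(\lambda)=h}M_e(\lambda).$$
We claim that
$$Q_x(h)Q_y(h')\ne0\ \Longrightarrow\ \|h-h'\|_1\le\operatorname{dist}(x,y).\tag{4}$$

For a step of type (i), both measurements are functions of the same $M_e$, so $\|h-h'\|_1$ is at most the cost. For a step of type (ii), the joint measurement of the unchanged players is the same in both contexts. Thus $h$ and $h'$ differ in at most one coordinate, and $\|h-h'\|_1\le1/2$. For a path, insert $1=\sum_{h''}Q_z(h'')$ at each intermediate vertex $z$, and apply the triangle inequality to a nonzero term. This proves (4).

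Let $Y$ be the graph on $\mathbb T_0^m$ in which $h\sim h'$ when $\|h-h'-\frac12\mathbf1\|_1\le2r$. It has no loops, since $m/2>2r$. We have $Q_{\bar y}(h'+\frac12\mathbf1)=Q_y(h')$. So (4) shows that, for $x\sim y$,
$$Q_x(h)Q_y(h')=0\quad\text{unless }h\sim h'.\tag{5}$$
In particular, $G$ has no loops.

For $\alpha\in\Omega=\mathbb T_0^m$, put
$$\phi(h,\alpha)=\frac1{4\pi r}\sum_{j=1}^m\cos2\pi(h_j+\alpha_j).$$
Hypothesis 1 of Theorem 3 holds because $\cos2\pi t$ is $2\pi$-Lipschitz and changes sign under $t\mapsto t+1/2$.

For uniform $\alpha$, the cosines are independent and bounded, with mean $0$ and variance $1/2$. By the Berry–Esseen theorem, $\Pr[|\phi(h,\alpha)|\le3]=O(1/L)$. Hence hypothesis 2 holds if $L_0$ is large.

Let $(P_{h,c})$ be the quantum $5$-colouring of $Y$ given by Theorem 3. By (5), the projections $\sum_hQ_x(h)\otimes P_{h,c}$ form a quantum $5$-colouring of $G$.

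Likewise, the projections
$$\sum_hQ_x(h)\otimes\operatorname{diag}\bigl(1_{\phi(h,\alpha)>1}\bigr)$$
are orthogonal on edges. They all have the same normalized rank, which is $1/2-O(1/L)$. This gives the bound on $\xi_f$. ∎

## 4. Soundness

Choose a random point by taking a random context and independent uniform tables. Rounding each table entry to a nearest element of $\mathbb T_0$, with a fixed rule for ties, gives a random vertex $[\xi]$. Note that $\operatorname{dist}(\xi,[\xi])\le1/4$.

**Proposition 10.** Suppose that $\operatorname{val}^*\le\eta$ and that $G$ is not the exceptional output. Let $P_x\in(\mathcal R^\omega,\tau)$ be projections with $P_xP_y=0$ for $x\sim y$. Then $\mathbb E\,\tau(P_{[\xi]})<\delta$.

*Proof.* Suppose instead that $\mathbb E\,\tau(P_{[\xi]})\ge\delta$. For operator-valued functions of $\xi$, write $\langle Z,Z'\rangle=\mathbb E\,\tau(Z^*Z')$, with norm $\|\cdot\|_2$. For a tuple $b=(b_a)$, put $\|b\|_2^2=\sum_a\|b_a\|_2^2$.

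**Step 1: a Lipschitz function.** Using joins of projections, define
$$P^t(\xi)=\bigvee_{y\in V(G):\ \operatorname{dist}(\xi,y)\le t}P_y,\qquad F(\xi)=\frac1r\int_0^rP^t(\xi)\,dt.$$
There are only finitely many such joins, so $F$ takes values in a finite-dimensional space of operators. Since $P^t(\xi)\le P^{t+\operatorname{dist}(\xi,\xi')}(\xi')$, we have, in operator norm,
$$\|F(\xi)-F(\xi')\|\le\operatorname{dist}(\xi,\xi')/r.\tag{6}$$

Every vertex within distance $r$ of $\xi$ is adjacent to every vertex within distance $r$ of $\bar\xi$. Hence $F(\xi)F(\bar\xi)=0$. Also $F(\xi)^2\ge\frac9{16}P^{1/4}(\xi)\ge\frac12P_{[\xi]}$, so $\|F\|_2^2\ge\delta/2$.

Let $F^\circ=F-\mathbb E_\theta F$, where $\mathbb E_\theta$ averages over the tables. The function $F(\xi)-F(\bar\xi)$ equals $F^\circ(\xi)-F^\circ(\bar\xi)$ and has squared norm $2\|F\|_2^2$. Therefore
$$\|F^\circ\|_2^2\ge\delta/4.\tag{7}$$

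**Step 2: the gradient is supported on winning answers.** Fix $e$. For each vertex $y$,
$$\operatorname{dist}((e,\theta),y)=\min_{(e,z)\in V(G)}\Bigl(\max_{\lambda\in\Lambda_e}\|\theta(\lambda)-z(\lambda)\|_1+\operatorname{dist}((e,z),y)\Bigr).$$
When finite, this is a piecewise affine function of $\theta$. Thus almost every $\theta$ has a neighbourhood in which the following hold.

* The vertices at distance less than $r$ form a fixed list $y_1,y_2,\dots$, in nondecreasing order of distance.
* In local coordinates, the distance to $y_i$ is a constant plus $\sum_j\sigma_{ij}\theta_{j,\lambda^i_j}$, for some fixed $\lambda^i\in\Lambda_e$ and signs $\sigma_{ij}$.

The projections $\Pi_i=\bigvee_{t\le i}P_{y_t}-\bigvee_{t<i}P_{y_t}$ are mutually orthogonal. In this neighbourhood,
$$F(\xi)=\sum_i\bigl(1-\operatorname{dist}(\xi,y_i)/r\bigr)\Pi_i.$$
Consequently
$$f_{j,a}:=r\,\frac{\partial F}{\partial\theta_{j,a}}=-\sum_{i:\ \lambda^i_j=a}\sigma_{ij}\Pi_i.$$
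These operators are self-adjoint and commute. Almost everywhere,
$$\sum_af_{j,a}^2\le1,\qquad f_{j,a}f_{j,a'}=0\quad(a\ne a').\tag{8}$$
For $j\ne l$, since every $\lambda^i$ belongs to $\Lambda_e$,
$$f_{j,a}f_{l,a'}=0\quad\text{unless $(a,a')$ wins the game between $j$ and $l$.}\tag{9}$$

**Step 3: smoothing.** Expand $F$ in a Fourier series in $\theta$. Let $F_\kappa$ be its component in the eigenspace of the positive Laplacian with eigenvalue $\kappa$. Every nonzero eigenvalue is at least $4\pi^2$. Since $F$ is Lipschitz, Parseval's identity and (8) give
$$\sum_\kappa\kappa\|F_\kappa\|_2^2=r^{-2}\sum_j\|f_j\|_2^2\le L^2.$$
Put $\kappa_0=8/\gamma$. The components with $\kappa>\kappa_0$ have total squared norm at most $\delta/8$. By (7), those with $0<\kappa\le\kappa_0$ have total squared norm at least $\delta/8$.

Let $T$ be the heat operator, which multiplies the $\kappa$-component by $e^{-\kappa/\kappa_0}$. It is convolution with a probability measure. Put $g_{j,a}=Tf_{j,a}$. Then
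$$\sum_{j,a}\langle g_{j,a},f_{j,a}\rangle=r^2\sum_\kappa\kappa e^{-\kappa/\kappa_0}\|F_\kappa\|_2^2\ge r^2\,\frac{4\pi^2}{e}\,\frac\delta8\ge m\gamma.\tag{10}$$

Let $\mathbb E_l$ be conditional expectation given the views and tables of all players other than $l$. Two points that agree on these data are at distance at most $1$: round, take a step of type (ii), and undo the rounding. By (6), $\|F-\mathbb E_lF\|_2\le1/r$.

For $j\ne l$, put $g^l_{j,a}=\mathbb E_lg_{j,a}$. The operator $\mathbb E_l$ commutes with $T$ and with $\partial/\partial\theta_{j,a}$. Hence, for each $l$,
$$\sum_{j\ne l}\|g_j-g_j^l\|_2^2\le r^2\Bigl(\sup_{\kappa\ge0}\kappa e^{-2\kappa/\kappa_0}\Bigr)\|F-\mathbb E_lF\|_2^2\le\kappa_0.\tag{11}$$
Operator convexity of the square, together with (8), gives
$$\sum_ag_{j,a}^2\le1,\qquad\sum_a(g^l_{j,a})^2\le1.\tag{12}$$

**Step 4: a strategy for the game.** We claim that, for $j<l$,
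$$\mathbb E\sum_{(a,a')\text{ winning}}\tau\bigl((g^l_{j,a})^2(g^j_{l,a'})^2\bigr)\le\eta,\tag{13}$$
where "winning" refers to the game between $j$ and $l$.

Fix all tables, and all question pairs other than $(u_{jl},v_{jl})$. That pair still has distribution $\mu$. Now $g_j^l$ depends only on $u_{jl}$, and $g_l^j$ depends only on $v_{jl}$.

By (12), their squares can be completed to POVMs, and completing them only increases the sum in (13). Retain from each outcome its answer in the game between $j$ and $l$.

For POVMs $(X^u_a)$ and $(Y^v_b)$ in $\mathcal R^\omega$, the correlation $\tau(X_a^uY_b^v)$ is a limit of the same expressions in matrix algebras. Each of those is realized by a strategy on a maximally entangled state. The winning probability is therefore at most $\operatorname{val}^*\le\eta$, which proves (13).

**Step 5: the contradiction.** For a tuple $b=(b_a)_{a\in\Sigma_j}$ of self-adjoint operator-valued functions, put $w_j(b)=\sum_ab_af_{j,a}$. By (8),
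$$\|w_j(b)\|_2\le\|b\|_2.\tag{14}$$
By traciality and (9), for $j\ne l$,
$$\langle w_j(g_j^l),w_l(g_l^j)\rangle=\mathbb E\sum_{(a,a')\text{ winning}}\tau\bigl(g^l_{j,a}\,g^j_{l,a'}\,f_{l,a'}f_{j,a}\bigr).$$
Apply Cauchy–Schwarz to the two products $g^l_{j,a}g^j_{l,a'}$ and $f_{l,a'}f_{j,a}$. The total squared norm of the first is at most $\eta$, by (13). That of the second is at most $1$, by (8). So this inner product has modulus at most $\sqrt\eta$.

Write $w_j=w_j(g_j)$. By (12) and (14), $\|w_j\|_2\le1$, and for $j\ne l$,
$$|\langle w_j,w_l\rangle|\le\sqrt\eta+\|g_j-g_j^l\|_2+\|g_l-g_l^j\|_2.$$
On the other hand, (10) says that $\mathbb E\,\tau\bigl(\frac1m\sum_jw_j\bigr)\ge\gamma$. Summing over $j,l$ and using (11), we obtain
$$\gamma^2\le\Bigl\|\frac1m\sum_jw_j\Bigr\|_2^2\le\frac1m+\sqrt\eta+2\sqrt{\kappa_0/m}.$$
Our choice of parameters makes each term on the right at most $\gamma^2/4$. This is a contradiction. ∎

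## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* If $\mathcal M$ halts, apply Proposition 9.

Suppose that $\mathcal M$ does not halt. The exceptional output $K_{k+1}$ has $\chi_{qa}=\xi_f=k+1$. Otherwise, a $k$-colouring in $\mathcal R^\omega$ would have a colour class of average trace at least $1/k$, contrary to Proposition 10. Since matrix algebras embed in $\mathcal R^\omega$ preserving the trace, the same proposition gives $\xi_f(G)\ge k$. ∎

*Proof of Corollary 2.*

1. Take $k\ge5$ with $k>\psi(5)$. Testing whether $A(G)<k$ would decide the halting problem.

2. We may assume $k\ge5$. The property $\chi_{qc}(G)>5$ is recursively enumerable, by the convergent semidefinite hierarchy of [PSSTW, §3]. It fails for the graph of every halting machine. If it held for the graph of every non-halting machine, non-halting would be recursively enumerable. So some non-halting machine gives a graph with $\chi_{qc}\le5$, and this graph has $\chi_{qa}>k$.

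3. Take $k=\chi(H)$. A quantum $5$-colouring of $G$ gives a quantum homomorphism to $H$. A quantum homomorphism to $H$ gives a quantum $k$-colouring of $G$. Hence such a homomorphism exists exactly when $\mathcal M$ halts. ∎

## 6. Colourings without a trace

*Proof of Theorem 5.* We prove the upper bound, and may assume that $G$ has an edge. Put $n=\lceil\bar\vartheta(G)\rceil\ge2$.

By [KMS], there are real unit vectors whose inner products on edges equal $-1/(\bar\vartheta(G)-1)$. Adding a common orthogonal component and normalizing gives unit vectors $v_x\in\mathbb R^d$ with
$$\langle v_x,v_y\rangle=-\frac1{n-1}\qquad(x\sim y).$$

Let $\mathcal F=\bigoplus_{l\ge0}\mathcal F_l$ be the full Fock space, where $\mathcal F_l=(\mathbb C^{n-1}\otimes\mathbb C^d)^{\otimes l}$. For $1\le i<n$, define isometries $S_{i,x}\xi=(e_i\otimes v_x)\otimes\xi$. They satisfy
$$S_{i,x}^*S_{j,y}=\delta_{ij}\langle v_x,v_y\rangle1.$$
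Define recursively
$$Z_x^0=\mathcal F_0,\qquad Z_x^{l+1}=\mathcal F_{l+1}\ominus\bigoplus_iS_{i,x}Z_x^l.$$
Then $\mathcal F$ is the orthogonal sum, over $l$, of the blocks $Z_x^l\oplus\bigoplus_iS_{i,x}Z_x^l$.

Let $\zeta$ be a primitive $n$-th root of unity. The $l$-th block is the orthogonal sum of the $n$ subspaces
$$\Bigl\{\xi+\sum_{i=1}^{n-1}\zeta^{ci}S_{i,x}\xi:\ \xi\in Z_x^l\Bigr\},\qquad c\in\mathbb Z/n\mathbb Z.$$
Give this subspace the colour $(c,\ l\bmod2)$.

Let $x\sim y$, and take vectors of the same colour arising from $\xi\in Z_x^l$ and $\xi'\in Z_y^{l'}$. If $l\ne l'$, then $|l-l'|\ge2$, so the vectors lie in disjoint sets of Fock levels. If $l=l'$, their inner product is
$$\langle\xi,\xi'\rangle\bigl(1+(n-1)\langle v_x,v_y\rangle\bigr)=0.$$
We have constructed a $2n$-colouring of $G$ in $B(\mathcal F)$. ∎

## References

[BDDW] R. Baraniuk, M. Davenport, R. DeVore, M. Wakin, *A simple proof of the restricted isometry property for random matrices*, Constr. Approx. 28 (2008).

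[BGH] M. Brannan, P. Ganesan, S. J. Harris, *The quantum-to-classical graph homomorphism game*, arXiv preprint, September 2020.

[Ci] L. Ciardo, *On the quantum chromatic gap*, arXiv:2503.23207.

[CM] L. Ciardo, A. Mottet, *On the quantum chromatic gap II*, arXiv:2610.40571.

[CMNSW] P. Cameron, A. Montanaro, M. Newman, S. Severini, A. Winter, *On the quantum chromatic number of a graph*, Electron. J. Combin. 14 (2007).

[Cu] E. Culf, *The complexity of entangled graph colouring via polymorphisms*, arXiv:2610.02565.

[CuM] E. Culf, K. Mastel, *RE-completeness of entangled constraint satisfaction problems*, arXiv preprint, 2024.

[DG] S. Dasgupta, A. Gupta, *An elementary proof of a theorem of Johnson and Lindenstrauss*, Random Structures Algorithms 22 (2003).

[FMW] Y. Fei, D. Minzer, S. Wang, *On the hardness of 4-to-1 games with perfect completeness*, arXiv:2610.12378.

[Ha] S. J. Harris, *Universality of graph homomorphism games and the quantum coloring problem*, Ann. Henri Poincaré 25 (2024).

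[HLW] S. Hoory, N. Linial, A. Wigderson, *Expander graphs and their applications*, Bull. Amer. Math. Soc. 43 (2006).

[Ji] Z. Ji, *Binary constraint system games and locally commutative reductions*, arXiv:1310.3794.

[JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright, H. Yuen, *MIP\* = RE*, arXiv:2001.04383.

[KMS] D. Karger, R. Motwani, M. Sudan, *Approximate graph coloring by semidefinite programming*, J. ACM 45 (1998).

[KN] C. B. Kidmose-Frederiksen, A. L. Nielsen, *Quantum n-coloring is undecidable for every n ≥ 3*, arXiv:2610.05280.

[KPS] S.-J. Kim, V. Paulsen, C. Schafhauser, *A synchronous game for binary constraint systems*, J. Math. Phys. 59 (2018).

[Lo] L. Lovász, *Kneser's conjecture, chromatic number, and homotopy*, J. Combin. Theory Ser. A 25 (1978).

[MR] L. Mančinska, D. Roberson, *Quantum homomorphisms*, J. Combin. Theory Ser. B 118 (2016).

[MSSV] L. Mančinska, P. Spaas, T. Spirig, M. Vernooij, *Gap-preserving reductions and RE-completeness of independent set games*, arXiv:2505.05253.

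[O1] OpenAI, *The factor-two hardness threshold for Vertex Cover*, preprint, github.com/openai/math, 2026.

[O2] OpenAI, *Hardness of finding large independent sets in three-colorable graphs*, preprint, github.com/openai/math, 2026.

[OP] C. Ortiz, V. Paulsen, *Quantum graph homomorphisms via operator systems*, arXiv:1505.00483.

[PSSTW] V. Paulsen, S. Severini, D. Stahlke, I. Todorov, A. Winter, *Estimating quantum chromatic numbers*, arXiv:1407.6918.

[Sl] W. Slofstra, *The set of quantum correlations is not closed*, Forum Math. Pi 7 (2019).

[Yu] H. Yuen, *A parallel repetition theorem for all entangled games*, ICALP 2016.
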